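\documentclass[11pt,a4paper]{article}

\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\title{Choosing Sunflower Cores Obliviously\\ By Markov Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand\E{\mathbb E}
\newcommand\KL{\operatorname{KL}}
\newcommand\kl{\operatorname{kl}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\eps{\varepsilon}
\newcommand\cF{\mathcal F}
\newcommand\cV{\mathcal V}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cU{\mathcal U}
\newcommand\cE{\mathcal E}

\begin{document}
\maketitle

\begin{abstract}
  How large must a hypergraph be before we can name a sunflower core for it
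  that will work together with the cores named for any other hypergraphs?
  More precisely, we wish to assign a core to every $d'$-uniform hypergraph
  with $d'\le d$ and more than $K^{d'}$ hyperedges, so that any $r$ of these
  hypergraphs can extend their cores to hyperedges by pairwise disjoint,
  non-empty petals. Taking the same hypergraph $r$ times yields a sunflower,
  so this strengthens the Sunflower Lemma that underlies hitting set
  kernels. Robust sunflowers show that $K=O(\log d)$ suffices for fixed~$r$,
  and they cannot give less. We determine the threshold: it is
  $K=\Theta(\log d/\log\log d)$, uniformly for $2\le r\le(\ln d)^{1/10}$. In
  particular, the constant base recently reported for plain sunflowers is
  impossible here. For the proof we show that every hypergraph of
  exponential size has a link that carries a fast Markov chain, and that
  several such chains can be steered away from one another without changing
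  the law of any of them.
\end{abstract}

\section{Introduction}

A \emph{sunflower} with $r$ petals and core $C$ consists of $r$ proper
supersets of~$C$, any two of which intersect exactly in~$C$. The Sunflower
Lemma of Erd\H os and Rado~\cite{ErdosR60} finds one in every $d$-uniform
hypergraph with more than $d!\,(r-1)^d$ hyperedges. It is the engine of the
classical kernelization for the hitting set problem, which replaces large
sunflowers by their cores. Chen, Flum and Huang~\cite{ChenFH17} and Bannach
and Tantau~\cite{BannachT18} parallelized this kernelization, the latter to
constant time, by choosing many cores at once and without coordination.
Their size bounds come from the Sunflower Lemma, used as a black box.

This paper is about the black box. Alweiss, Lovett, Wu and
Zhang~\cite{ALWZ21} lowered the bound to roughly $(\log d)^d$. Their proof
chooses cores without coordination in a very strong sense: the core is
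chosen so that a random half of the vertices is likely to contain a petal.
Two such cores therefore have disjoint petals \emph{even if they were chosen
for different hypergraphs.} They also showed that the base $\log d$ is
necessary for cores of their kind. This leaves open whether it is necessary
for uncoordinated choices, or whether it is only the price of using random
halves.

\paragraph*{Our Contributions.}

We answer this question and find the exact order of the base. The
\emph{link} $H/C$ of a hypergraph $H=(V,E)$ at a set~$C$ has the hyperedges
$e\setminus C$ with $C\subsetneq e\in E$. A \emph{rainbow matching} of
hypergraphs $G_1,\dots,G_r$ is a choice of pairwise disjoint hyperedges, one
from each~$G_i$. We call $H$ \emph{$(K,d)$-large} if it is $d'$-uniform for
some $1\le d'\le d$ and has more than $K^{d'}$ hyperedges.

\begin{definition}[Oblivious Core Rule]\label{def-rule}
  An \emph{oblivious core rule for $(K,d,r)$} assigns a set $C(H)$ to every
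  $(K,d)$-large hypergraph~$H$ such that, for all $(K,d)$-large hypergraphs
  $H_1,\dots,H_r$ on a common vertex set (repetitions allowed), the links
  $H_1/C(H_1),\dots,H_r/C(H_r)$ have a rainbow matching.
\end{definition}

\begin{theorem}[Main Theorem]\label{thm-main}
  There are constants $c_1,c_2,d_0>0$ such that the following holds for all
  $d\ge d_0$ and $2\le r\le(\ln d)^{1/10}$.
  \begin{enumerate}
  \item If $K\ge c_1\ln d/\ln\ln d$, there is an oblivious core rule for
    $(K,d,r)$.
  \item If $K\le c_2\ln d/\ln\ln d$, there is none.
  \end{enumerate}
\end{theorem}
The first part is the main work. Applying it with $H_1=\dots=H_r$ gives a
bound for plain sunflowers:
\begin{corollary}\label{cor-sunflower}
  For $d\ge d_0$ and $2\le r\le(\ln d)^{1/10}$, every $d$-uniform hypergraph
  with more than $(c_1\ln d/\ln\ln d)^d$ hyperedges contains a sunflower with
  $r$ petals.
\end{corollary}

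The proof rests on two ideas. The first is to replace a random vertex set by
a \emph{moving} one: a Markov chain of vertex sets that always contains a
petal, acquires each vertex only at a small rate~$p$, and yet lets go of
every vertex quickly. We prove that every $d$-uniform hypergraph with more
than $(\mathrm e/p)^d$ hyperedges has a link that carries such a chain. No
factor $\log d$ appears in this statement. The core and the chain are both
read off from the minimizer of one functional.

The second idea is to run $r$ such chains side by side. A chain never
acquires a vertex that another one holds, so overlaps can only disappear.
The danger is that this restriction changes the behavior of the chains. We
hide it in random noise so well that each chain, taken alone, has
\emph{exactly} its original law. An entropy inequality shows that the hiding
succeeds as long as $p\ln d$ is small compared to $\ln(1/p)$. This is the
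source of the factor $\log\log d$.

\paragraph*{Related Work.}

The bound of~\cite{ALWZ21} was sharpened by Rao~\cite{Rao20}, building on
Frankston, Kahn, Narayanan and Park~\cite{FKNP21}, and then by Bell,
Chueluecha and Warnke~\cite{BCW21} to $O(r\log d)^d$. All of these proofs use
random vertex sets as in the robust sunflowers of Rossman~\cite{Rossman14}.
Erd\H os and Rado conjectured a base that depends only on~$r$. This was
recently shown for bounded VC-dimension~\cite{GeWXZ26}, and the related
conjecture of Erd\H os and Szemer\'edi was proved in~\cite{BucicHL26}.

According to~\cite{Friends26}, a very recent preprint by OpenAI proves the
Erd\H os--Rado conjecture in full, using the asymptotic spectrum of tensors.
We have not seen that preprint and do not use it. Granting its result,
\emph{Corollary~\ref{cor-sunflower} is not the best bound for plain
sunflowers with a fixed number of petals,} although it improves
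on~\cite{ALWZ21,Rao20,BCW21}. The claim of this paper is
Theorem~\ref{thm-main}. That theorem concerns a stronger property, and by
its second part the constant base of the conjecture is false for this
property. We also do not claim smaller hitting set kernels; direct arguments
already give kernels with $(k+1)^d$ hyperedges for solution
size~$k$~\cite{FafianieK15}.

Our lower bound combines the intersecting families of Lovett, Solomon and
Zhang~\cite{LovettSZ19} with the coding trick of~\cite{ALWZ21}. Splitting a
measure until the pieces are well-behaved is the idea behind expander
decompositions~\cite{KannanVV04} and the measure decompositions of
Austin~\cite{Austin18} and Eldan~\cite{Eldan20}. Proving correlation
inequalities in entropy form goes back to the theory of Brascamp--Lieb
inequalities, see~\cite{CarlenC09}. To our knowledge, the functional and the
coupling used below are new.

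\paragraph*{Organization of This Paper.}

Section~\ref{sec-prelim} collects the tools that we cite.
Section~\ref{sec-known} reviews the known upper bound and turns a known
construction into the lower bound. Section~\ref{sec-mobile} explains why
random vertex sets cannot close the gap and introduces mobile hypergraphs.
Section~\ref{sec-rule} proves the upper bound.

\section{Preliminaries}\label{sec-prelim}

All vertex sets are finite. We write $Z+x$ and $Z-x$ for adding and removing
a vertex. For a set~$W$, the random set $W_\rho$ contains each element
of~$W$ independently with probability~$\rho$. A random set~$O$ is
\emph{$q$-spread} if $\Pr[S\subseteq O]\le q^{|S|}$ for all~$S$.

\begin{fact}[Spread Lemma, \cite{FKNP21}]\label{fact-spread}
  There is a constant $c_0$ with the following property. Let $O$ be a
  $q$-spread random subset of~$W$, let $n\ge\max\{2,|W|\}$, and let
  $c_0\,q\ln n\le\rho\le1$. Then, with probability at least $1/2$, the set
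  $W_\rho$ contains a set from the support of~$O$.
\end{fact}

\begin{fact}[\cite{Strassen65}]\label{fact-strassen}
  Let $O$ and $M$ be random subsets of a finite set. If
  $\Pr[O\in\cU]\le\Pr[M\in\cU]+\eps$ for every family $\cU$ that is closed
  under supersets, then $O$ and $M$ have a coupling with
  $\Pr[O\not\subseteq M]\le\eps$.
\end{fact}

We write $\KL(\cdot\|\cdot)$ for relative entropy, $\kl(a\|b)$ for the
relative entropy of two coins with biases $a$ and~$b$, and
$\Ent_\zeta(f)=\E_\zeta[f\ln f]-\E_\zeta[f]\ln\E_\zeta[f]$.

\begin{fact}[Log-Sobolev Inequality for the Biased Cube, \cite{DiaconisS96}]
  \label{fact-lsi}
  Let $0<p\le1/4$ and let $\pi$ be the law of $W_p$. Then every
  $f\colon2^W\to\mathbb R$ satisfies
  \[
    \Ent_\pi(f^2)\le 2\ln(1/p)\sum_{Z\subseteq W}\ \sum_{x\in W\setminus Z}
    \pi(Z+x)\bigl(f(Z+x)-f(Z)\bigr)^2 .
  \]
\end{fact}
(The sharp constant is $\frac{1-p}{1-2p}\ln\frac{1-p}{p}$.) We also use the
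variational inequality $\E_Q[f]\le\KL(Q\|P)+\ln\E_P[\mathrm e^f]$ and
Hoeffding's lemma.

Let $Q\ll P$ be two probability measures, and let $F$ and $G$ be random
variables with finitely many values. We abbreviate
\[
  D(F\mid G)=\sum_g Q(G=g)\,\KL\bigl(Q_{F\mid G=g}\,\big\|\,P_{F\mid G=g}\bigr)
\]
and write $D(F)$ if there is no~$G$. We will use two rules.
\begin{itemize}
\item \emph{Chain rule:} $D(F,F'\mid G)=D(F\mid G)+D(F'\mid F,G)$. In
  particular, replacing $F$ by a function of $(F,G)$ cannot increase
  $D(F\mid G)$.
\item \emph{Conditioning rule:} If $G$ is a function of $G'$ and the $P$-law
  of $F$ given $G'$ depends only on~$G$, then $D(F\mid G)\le D(F\mid G')$.
  This is the convexity of relative entropy.
\end{itemize}

\section{Known Core Rules and Known Obstacles}\label{sec-known}

\subsection{The Known Rule: Robust Sunflowers}

\begin{fact}[Robust Sunflower Lemma, \cite{ALWZ21,Rao20}]\label{fact-robust}
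  There is a constant $c$ such that, for $r\ge2$, every
  $(c\,r\ln(rd),d)$-large hypergraph $H=(V,E)$ has a set $C$ for which
  $V_{1/r}$ contains a hyperedge of $H/C$ with probability greater than
  $1-1/r$.
\end{fact}
This is an oblivious core rule. Given $H_1,\dots,H_r$, color the vertices
randomly with $r$ colors. By the union bound, with positive probability the
$i$th color class contains a hyperedge of the $i$th link for every~$i$.

The argument cannot be improved. Already for $r=2$ there are $d$-uniform
hypergraphs with $((\log_2d)/8)^{d-\sqrt d}$ hyperedges that have no such
set~$C$ \cite[Lemma~3.1]{ALWZ21}.

\subsection{The Known Obstacle: Blocks and Transversals}

Take disjoint \emph{blocks} of $b$ vertices each. A \emph{transversal} has
one vertex in every block, so it meets every block. There are many
transversals, and if the number of blocks is about $b^b$, there are also many
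blocks. This is the idea behind the intersecting families
of~\cite{LovettSZ19}. To turn it into a lower bound for core rules, we must
make sure that no core can spoil it.

\begin{lemma}\label{lem-lower}
  Let $d$ be sufficiently large, $r\ge2$, and
  $K=\lfloor\ln d/(20\ln\ln d)\rfloor$. There is no oblivious core rule for
  $(K,d,r)$.
\end{lemma}
\begin{proof}
  Take $d$ blocks of size $b=8K$ and let $\eps=1/\log_2b$. At most
  $2^db^{\eps d}=4^d$ transversals differ from a given one in at most
  $\eps d$ blocks. Choosing greedily, we obtain a hypergraph $H_1$ of at
  least $(b/4)^d>K^d$ transversals, any two of which differ in more than
  $\eps d$ blocks.

  Suppose that a rule exists. Applying it to $r$ copies of one
  hypergraph~$H$ shows that $C(H)$ lies in two distinct hyperedges of~$H$.
  Hence more than $\eps d$ blocks are disjoint from $C(H_1)$, and every
  hyperedge of $H_1/C(H_1)$ meets each of them.

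  We have $K^b\le d^{2/5}$, so $K^b+1\le\eps d$. Let the hyperedges of $H_2$
  be $K^b+1$ of these blocks. Then $H_2$ is $(K,d)$-large, and
  $C(H_2)=\emptyset$ because its hyperedges are pairwise disjoint. Every
  hyperedge of $H_1/C(H_1)$ meets every hyperedge of $H_2/C(H_2)$, which is a
  contradiction.
\end{proof}

\section{Mobile Hypergraphs}\label{sec-mobile}

\paragraph*{The Difficulty: Random Sets Miss Blocks.}

Consider the transversals of $d$ blocks of size~$b$. A random half of the
vertices misses a given block with probability $2^{-b}$, so it contains a
transversal only if $b$ is about $\log_2d$ or larger. This is the reason for
the base $\log d$ in Fact~\ref{fact-robust}. The failure is artificial, since
two disjoint transversals exist as soon as $b\ge2$. In a general hypergraph,
however, we do not know where the blocks are. They may overlap, and they may
depend on the rest of the hyperedge, so we cannot simply split each of them
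evenly.

\paragraph*{The Solution: Moving Sets Instead of Random Sets.}

Think of a set that receives each vertex at rate $p\approx1/b$ and discards
each of its vertices at rate~$1$, except that it never discards its last
vertex in a block. This set always contains a transversal. It is sparse, and
no vertex stays in it for long, because a replacement soon arrives. The
following definition keeps these features and forgets the blocks.

\begin{definition}[Mobile Hypergraph]\label{def-mobile}
  A hypergraph $G=(V,E)$ is \emph{$p$-mobile} if there is a stationary
  continuous-time Markov chain $(Z_t)_{t\ge0}$ on subsets of~$V$ with the
  following properties:
  \begin{enumerate}
  \item Every state contains a hyperedge of~$G$.
  \item Every transition adds or removes one vertex, and every single
    addition has rate at most~$2p$.
  \item For all $S\subseteq V$ and $t\ge0$ we have
    $\Pr[\,S\subseteq Z_s\text{ for all }s\in[0,t]\,]\le\mathrm e^{-t|S|/32}$.
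  \end{enumerate}
\end{definition}

A large hypergraph need not be mobile. A vertex may lie in all hyperedges, or
it may determine so much of the rest of a hyperedge that it cannot be
exchanged. Such vertices will end up in the core.

\section{The Oblivious Core Rule}\label{sec-rule}

We construct the rule in two steps:
\begin{enumerate}
\item We show that every large hypergraph has a mobile link.
\item We show that any $r$ mobile hypergraphs have a rainbow matching.
\end{enumerate}
The rule then assigns to $H$ a set at which its link is mobile.

\paragraph*{Step 1: Large Hypergraphs Have Mobile Links.}

\begin{theorem}[Mobile Link Theorem]\label{thm-link}
  Let $0<p\le10^{-6}$ and let $H=(V,E)$ be $d$-uniform with
  $|E|>(\mathrm e/p)^d$. Then there is a set $C$ with $|C|<d$ such that $H/C$
  is $p$-mobile.
\end{theorem}

For disjoint sets $C,V'\subseteq V$, let $\pi$ be the law of $V'_p$, and for
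$Z\subseteq V'$ let
\[
  N(Z)=\bigl|\{A\subseteq Z\mid C\cup A\in E\}\bigr| .
\]
A \emph{configuration} is a triple $(C,V',\chi)$, where $\chi$ is a
non-negative function on $\{Z\subseteq V'\mid N(Z)>0\}$ such that
\[
  \zeta(Z)=\pi(Z)\,N(Z)\,\chi(Z)
\]
is a probability distribution. Put $\Delta(u,v)=(u-v)^2/(u+v)$, with
$\Delta(0,0)=0$. The \emph{roughness} and the \emph{cost} of the
configuration are
\begin{align*}
  \Gamma&=\sum_{Z:\,N(Z)>0}\ \sum_{x\in V'\setminus Z}
          \pi(Z+x)\,N(Z)\,\Delta\bigl(\chi(Z),\chi(Z+x)\bigr),\\
  J&=\Gamma-a\,\KL(\zeta\|\pi)-\E_\zeta[\ln N]+(d-|C|),
     \qquad\text{where } a=\frac1{4\ln(1/p)} .
\end{align*}
Note that $\Gamma$ is linear in~$N$ and homogeneous of degree one in~$\chi$.
There are finitely many pairs $(C,V')$, and for each of them $J$ is a
continuous function on a compact set. \emph{We fix a configuration of minimum
cost} and establish its properties in four lemmas.

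\begin{lemma}\label{lem-nontrivial}
  $|C|<d$.
\end{lemma}
\begin{proof}
  Consider first the configuration with $C=\emptyset$, $V'=V$, and the
  constant function $\chi=1/(|E|p^d)$. It has $\Gamma=0$ and
  $\E_\zeta[\ln N]=\KL(\zeta\|\pi)+\ln(|E|p^d)$. Its cost is thus at most
  $d-\ln(|E|p^d)<0$.

  On the other hand, a configuration with $|C|=d$ has $N\equiv1$, and so
  $\KL(\zeta\|\pi)=\Ent_\pi(\chi)$. Since
  $\Delta(u,v)\ge(\sqrt u-\sqrt v)^2$, Fact~\ref{fact-lsi} applied to
  $\sqrt\chi$ gives $a\KL(\zeta\|\pi)\le\Gamma/2$. Such a configuration has
  non-negative cost and is not a minimizer.
\end{proof}

\begin{lemma}\label{lem-frozen}
  No vertex lies in all sets of the support of~$\zeta$.
\end{lemma}
\begin{proof}
  Suppose that $x$ does. We either discard $x$ or move it into the core. Let
  $V''=V'-x$, let $\pi''$ be the law of $V''_p$, and let $C_0=C$ and
  $C_1=C+x$. The counting functions of the pairs $(C_i,V'')$ are
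  \[
    N_0(Z)=N(Z)\quad\text{and}\quad N_1(Z)=N(Z+x)-N(Z)
    \qquad(Z\subseteq V'').
  \]
  Put $m_i=\sum_{Z\subseteq V''}\pi(Z+x)N_i(Z)\chi(Z+x)$, so that
  $m_0+m_1=1$. For each $i$ with $m_i>0$, the function
  $\chi_i(Z)=p\,\chi(Z+x)/m_i$ defines a configuration $(C_i,V'',\chi_i)$.
  Let $\zeta_i$, $\Gamma_i$ and $J_i$ be its distribution, roughness and
  cost. We average each term of the cost with the weights~$m_i$.
  \begin{enumerate}
  \item The terms of $\Gamma$ in which $x$ is the added vertex have
    $\chi(Z)=0$, so they sum to~$m_0$. The terms in which $Z$ already
    contains $x$ sum to at least $\sum_im_i\Gamma_i$, by linearity and
    homogeneity. Hence $\sum_im_i\Gamma_i\le\Gamma-m_0$.
  \item The mixture $\sum_im_i\zeta_i$ is the law of $Z-x$ under~$\zeta$. Its
    relative entropy with respect to $\pi''$ is $\KL(\zeta\|\pi)-\ln(1/p)$.
    By convexity,
    $-a\sum_im_i\KL(\zeta_i\|\pi'')\le-a\KL(\zeta\|\pi)+\frac14$.
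  \item Since
    $\sum_i\frac{N_i}{N_0+N_1}\ln N_i\ge\ln(N_0+N_1)-\ln2$, we have
    $-\sum_im_i\E_{\zeta_i}[\ln N_i]\le-\E_\zeta[\ln N]+\ln2$.
  \item Finally, $\sum_im_i(d-|C_i|)=d-|C|-m_1$.
  \end{enumerate}
  Altogether $\sum_im_iJ_i\le J-1+\frac14+\ln2<J$, contradicting minimality.
\end{proof}

We now define the chain. Let $h(u,v)=uv/(u+v)$, with $h(0,0)=0$, so that
$\Delta(u,v)=u+v-4h(u,v)$. Give the pair $\{Z,Z+x\}$ the conductance
\[
  c(Z,x)=\pi(Z+x)\,N(Z)\,h\bigl(\chi(Z),\chi(Z+x)\bigr),
\]
which is zero unless both sets are in the support of~$\zeta$. The chain moves
from $Z$ to $Z+x$ at rate $c(Z,x)/\zeta(Z)$ and back at rate
$c(Z,x)/\zeta(Z+x)$. It is reversible with respect to~$\zeta$, and we start
it in~$\zeta$. The rate of an addition is
\begin{equation}\label{eq-rate}
  \frac{c(Z,x)}{\zeta(Z)}
  =\frac p{1-p}\cdot\frac{\chi(Z+x)}{\chi(Z)+\chi(Z+x)}\le2p,
\end{equation}
and the Dirichlet form is
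$\cE(g)=\sum_{Z}\sum_{x\notin Z}c(Z,x)\,(g(Z+x)-g(Z))^2$.

\begin{lemma}\label{lem-lsi}
  Every function $g$ satisfies $\Ent_\zeta(g^2)\le16\ln(1/p)\,\cE(g)$.
\end{lemma}
\begin{proof}
  We may assume $\E_\zeta[g^2]>0$. Let $f=\eps g^2$ for a small $\eps>0$ and
  let $m=\E_\zeta[f]$. Split $\chi$ into $f\chi/m$ and $(1-f)\chi/(1-m)$.
  Both define configurations with the same $C$ and~$V'$. We average their
  costs with the weights $m$ and $1-m$. The last two terms of the cost are
  unchanged by this. The relative entropy increases by
  $\Ent_\zeta(f)+\Ent_\zeta(1-f)\ge\eps\Ent_\zeta(g^2)$.

  It remains to bound the increase in roughness. Fix $Z$ and~$x$, and write
  $u,v$ for the values of $\chi$ and $s,t$ for the values of $f$ at $Z$ and
  $Z+x$. The corresponding term increases by $4\pi(Z+x)N(Z)$ times
  \[
    B=h(u,v)-h(su,tv)-h\bigl((1-s)u,(1-t)v\bigr).
  \]
  We have $B=0$ if $uv=0$ or $s=t=0$. Otherwise, let $\theta=u/(u+v)$ and
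  $\mu=\theta s+(1-\theta)t$. Then
  \[
    B=h(u,v)\Bigl(1-\frac{st}{\mu}-\frac{(1-s)(1-t)}{1-\mu}\Bigr)
     =h(u,v)\,\frac{\theta(1-\theta)(s-t)^2}{\mu(1-\mu)}
     \le h(u,v)\,\frac{(\sqrt s-\sqrt t)^2}{1-\mu},
  \]
  because $(\sqrt s+\sqrt t)^2\le\mu/(\theta(1-\theta))$ by Cauchy--Schwarz.
  So the roughness increases by at most $4\eps\,\cE(g)/(1-\eps\max g^2)$.

  By minimality, the averaged cost is at least~$J$. Dividing by $\eps$ and
  letting $\eps\to0$ yields $a\Ent_\zeta(g^2)\le4\cE(g)$.
\end{proof}

\begin{lemma}\label{lem-light}
  For every set $S$ we have $\zeta(S\subseteq Z)\le p^{|S|/2}$.
\end{lemma}
\begin{proof}
  We use induction on $s=|S|\ge1$. For $S=\{x\}$, let $y=\zeta(x\notin Z)$,
  which is positive by Lemma~\ref{lem-frozen}. The indicator $g$ of
  $x\notin Z$ has $\Ent_\zeta(g^2)=y\ln(1/y)$, and $\cE(g)\le2py$
  by~\eqref{eq-rate}. Lemma~\ref{lem-lsi} gives
  \[
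    1-y\le\ln(1/y)\le32\,p\ln(1/p)\le\sqrt p .
  \]
  For $s\ge2$, let $z=\zeta(S\subseteq Z)$ and let $g$ be the indicator of
  $S\subseteq Z$. By induction $z\le p^{(s-1)/2}$, so
  $\Ent_\zeta(g^2)\ge z\,(s-1)\ln(1/p)/2$. By~\eqref{eq-rate} and induction,
  \[
    \cE(g)\le\sum_{x\in S}2p\,\zeta(S-x\subseteq Z)\le2ps\,p^{(s-1)/2}.
  \]
  Lemma~\ref{lem-lsi} now gives $z\le128\,p\cdot p^{(s-1)/2}\le p^{s/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-link}]
  Every state has $N(Z)>0$. By Lemma~\ref{lem-nontrivial}, it thus contains a
  hyperedge of $H/C$. The second property of Definition~\ref{def-mobile}
  is~\eqref{eq-rate}.

  For the third, let $\Lambda$ be the set of states containing~$S$, which we
  may assume to be non-empty. If $g$ vanishes outside~$\Lambda$, then
  Jensen's inequality gives
  $\Ent_\zeta(g^2)\ge\E_\zeta[g^2]\ln(1/\zeta(\Lambda))$. Together with
  Lemmas~\ref{lem-lsi} and~\ref{lem-light}, this shows
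  $\cE(g)\ge\frac{|S|}{32}\E_\zeta[g^2]$. Hence the generator $L_\Lambda$ of
  the chain killed on leaving $\Lambda$ has all its eigenvalues at most
  $-|S|/32$. It is self-adjoint, so the probability of staying in $\Lambda$
  during $[0,t]$ is
  $\langle1_\Lambda,\mathrm e^{tL_\Lambda}1_\Lambda\rangle_\zeta
  \le\mathrm e^{-t|S|/32}$.
\end{proof}

\paragraph*{Step 2: Mobile Hypergraphs Have Rainbow Matchings.}

\begin{theorem}[Matching Theorem]\label{thm-matching}
  Let $d$ be sufficiently large, $2\le r\le(\ln d)^{1/10}$, and
  $p=10^{-9}\ln\ln d/\ln d$. Let $G_1,\dots,G_r$ be $p$-mobile hypergraphs on
  a common vertex set, with hyperedges of size at most~$d$. Then they have a
  rainbow matching.
\end{theorem}

Each hypergraph will be handled by a \emph{player} who runs its chain. The
players take turns, and in each turn one chain advances by a long stretch of
time. The vertices that arrive for a player must avoid the states of all
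other players. Such a state has a \emph{young} part, which arrived in its
owner's last turn, and an \emph{old} part. The young part lies inside a known
product set and is easy to avoid. The old part is extremely spread, so we can
cover it by a very sparse product set, which we call a \emph{mask.}

We need two lemmas as preparation. The first one produces masks.

\begin{lemma}\label{lem-mask}
  Let $O$ be a $q$-spread random subset of~$W$, let $n\ge\max\{2,|W|\}$, let
  $0<\eps<1$, and let
  $\lceil\log_2(1/\eps)\rceil\,c_0\,(q/\eps)\ln n\le\eta\le1$. Then $O$ can be
  coupled with $M\sim W_\eta$ so that $\Pr[O\not\subseteq M]\le\eps$.
\end{lemma}
\begin{proof}
  We verify the hypothesis of Fact~\ref{fact-strassen}. Let $\cU$ be closed
  under supersets with $\Pr[O\in\cU]>\eps$. Conditioned on $O\in\cU$, the set
  $O$ is $(q/\eps)$-spread. We can realize $M$ as a superset of
  $\lceil\log_2(1/\eps)\rceil$ independent sets $W_\rho$ with
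  $\rho=c_0(q/\eps)\ln n$. By Fact~\ref{fact-spread}, each of them lies
  in~$\cU$ with probability at least $1/2$. So $\Pr[M\in\cU]\ge1-\eps$.
\end{proof}

The second lemma says that deleting a sparse set reveals little about that
set. Random sets $(Y,U)$ form a \emph{$(\rho,\sigma)$-pair} if, independently
for each vertex, the vertex is put into $Y$ with probability~$\rho$ and, if
it is not put into~$Y$, it is put into $U$ with probability~$\sigma$.

\begin{lemma}\label{lem-pair}
  Let $0<\rho\le\mathrm e^{-2}$ and $0<\sigma\le1/2$. Suppose that, under~$P$,
  the sets $(Y,U)$ form a $(\rho,\sigma)$-pair that is independent of~$G$.
  Then for all $Q\ll P$ and $0<\eps\le1$,
  \begin{align}
    D(U\mid G)&\le2\,D(U\mid Y,G)+\frac{8\sigma}{\ln(1/\rho)}\,D(Y\mid G),
                \label{eq-pair-a}\\
    D(U\mid G)&\le(1+\eps)\,D(U\mid Y,G)
                +\frac{16}{\eps\ln(1/\rho)}\,D(Y\mid G).\label{eq-pair-b}
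  \end{align}
\end{lemma}
\begin{proof}
  We may fix the value of~$G$. Both claims have the form
  $D(U)\le\lambda D(U\mid Y)+\theta D(Y)$ with $\lambda\ge1$. For $\theta\ge1$
  this follows from the chain rule. For $\theta<1$ it is equivalent to
  \[
    D(U)+(\lambda-\theta)D(Y)\le\lambda D(Y,U),
  \]
  where all coefficients are positive. By the chain rule and the conditioning
  rule, it suffices to prove this for a single vertex: apply it to each
  vertex, conditioned on the restrictions of $Y$ and $U$ to the earlier
  vertices, and sum.

  For a single vertex, let $y$ and $u$ be the $Q$-probabilities that it lies
  in $Y$ and in~$U$. Put $u_0=(1-\rho)\sigma$ and $u_1=(1-y)\sigma$. Then
  $D(U)=\kl(u\|u_0)$ and $D(Y)=\kl(y\|\rho)$, and convexity gives
  $\kl(u\|u_1)\le D(U\mid Y)$. Let $1+\xi$ be the density of the coin $u_1$
  with respect to the coin~$u_0$. The variational inequality, applied to
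  $\ln(1+\xi)/\eps$, yields
  \[
    \kl(u\|u_0)=\kl(u\|u_1)+\E_u[\ln(1+\xi)]
    \le(1+\eps)\kl(u\|u_1)+\eps\ln\E_{u_0}\bigl[(1+\xi)^{1+1/\eps}\bigr].
  \]
  We have $\E_{u_0}[\xi]=0$ and $|\xi|\le2|y-\rho|$. For $\eps=1$, the last
  term is at most
  \[
    \E_{u_0}[\xi^2]=\frac{\sigma^2(y-\rho)^2}{u_0(1-u_0)}\le4\sigma(y-\rho)^2.
  \]
  For general $\eps$, Hoeffding's lemma bounds it by
  $2\eps(1+1/\eps)^2(y-\rho)^2\le8(y-\rho)^2/\eps$.

  It remains to compare $(y-\rho)^2$ with $D(Y)$. The second derivative of
  $\kl(t\|\rho)$ is $1/(t(1-t))$. At $t=\rho+s(y-\rho)$ with $0<s<1$, this is
  at least $1/(\rho+s)$. Taylor's formula gives
  \[
    \kl(y\|\rho)\ge(y-\rho)^2\int_0^1\frac{1-s}{\rho+s}\,ds
    \ge(y-\rho)^2\bigl(\ln(1/\rho)-1\bigr)
    \ge\tfrac12\ln(1/\rho)\,(y-\rho)^2.\qedhere
  \]
\end{proof}

We now describe the process. Let $\ell=\ln d$ and
\[
  \tau=\ell^{5/6},\qquad
  T=\lceil10^3\ell/\tau\rceil+1,\qquad
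  \gamma=10^{-5}\tau/\ell,\qquad
  \eta=\exp(-\ell^{2/3}),\qquad
  u=1-\mathrm e^{-2p\tau}.
\]
By continuity there is a $\delta\in[2u,3u]$ with
$\delta(1-\delta)^{r-1}(1-\eta)/2=u$. We have $\delta\le6p\tau$, and so
$r\delta\le\ell^{-1/20}$ for large~$d$. Therefore
\begin{equation}\label{eq-parameters}
  \frac{16\,\delta}{\ln(1/(r\delta))}\le\frac{1920\,p\tau}{\ln\ell}\le\gamma
  \qquad\text{and}\qquad
  T\cdot\frac{16}{\gamma\ln(1/\eta)}=O(\ell^{-1/3})\le\gamma .
\end{equation}
The first of these inequalities is the one that determines the value of~$p$.

For each player~$i$, fix a hyperedge $A_i(Z)\subseteq Z$ of $G_i$ in every
state $Z$ of the $i$th chain. Let $\mu_i(x)$ be the stationary probability
that $x\in A_i(Z)$, so $\sum_x\mu_i(x)\le d$. The players will coordinate
only on the set
\[
  W=\{x\mid\mu_i(x)\ge d^{-20}\text{ for some }i\},
  \qquad\text{which has size at most }r\,d^{21}\le d^{22}.
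\]

By the second property of Definition~\ref{def-mobile}, we can realize each
chain so that a vertex is added only when its own Poisson clock of rate $2p$
rings. Consider a time interval of length~$\tau$, and let $U$ be the set of
vertices of $W$ whose clock rings in it. Then $U\sim W_u$ is independent of
the initial state~$Z$. Let $\Phi_i(Z,U)$ be the conditional law of the final
state $Z'$ of the $i$th chain, given $Z$ and~$U$. The \emph{old part} of $Z'$
is $(Z'\cap W)\setminus U$. Its vertices were present during the whole
interval.

The process has steps $j=1-r,\dots,rT$, and step $j$ belongs to the player
$i\equiv j\pmod r$. In a step $j\le0$ we draw, independently, a set
$X_j\sim W_\delta$ and then a stationary state $Z_j$ of that player's chain.
The player's \emph{view} is $\cV_j=Z_j$. A step $j\ge1$ of player~$i$ is as
follows.
\begin{enumerate}
\item Draw a fresh set $X_j\sim W_\delta$. Put
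  $Y_j=X_{j-r+1}\cup\dots\cup X_{j-1}$ and $R_j=X_j\setminus Y_j$.
\item Let $\bar O_j=O_{j-r+1}\cup\dots\cup O_{j-1}$ if $j>r$, and
  $\bar O_j=\emptyset$ otherwise. For each value of $(\cV_{j-r},R_j)$, fix a
  coupling of the conditional law of $\bar O_j$ with a set $M\sim W_\eta$ that
  minimizes $\Pr[\bar O_j\not\subseteq M]$. Draw the mask $M_j$ from this
  coupling, given the actual value of~$\bar O_j$.
\item Draw a fresh set $X'_j\sim W_{1/2}$ and put
  $U_j=(R_j\cap X'_j)\setminus M_j$.
\item Draw $Z_j$ from $\Phi_i(Z_{j-r},U_j)$. Put $O_j=(Z_j\cap W)\setminus U_j$
  and $\cV_j=(\cV_{j-r},R_j,U_j,Z_j)$.
\end{enumerate}
Let $\cF_j$ denote everything drawn up to the end of step~$j$. Note that a
mask is not part of anybody's view. Note also that the process is well-defined
whether or not the masks succeed in covering the old parts.

\begin{lemma}\label{lem-law}
  The states of each player, together with the sets $U_j$ of that player,
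  have the same joint law as in the stationary chain observed at multiples
  of~$\tau$. In particular, for all $j\ge1$ and $S\subseteq W$,
  \[
    \Pr[S\subseteq O_j]\le\mathrm e^{-\tau|S|/32}.
  \]
\end{lemma}
\begin{proof}
  The set $R_j$ is a function of $X_{j-r+1},\dots,X_j$. It is therefore
  independent of $\cF_{j-r}$ and has the law $W_{\delta(1-\delta)^{r-1}}$. By
  construction, $M_j\sim W_\eta$ is independent of $(\cV_{j-r},R_j)$, and
  $X'_j$ is independent of everything before it. By the choice of~$\delta$,
  the set $U_j$ thus has the law $W_u$ and is independent of~$\cV_{j-r}$.
  This proves the first claim. The second follows from the third property of
  Definition~\ref{def-mobile}.
\end{proof}

The masks can only work if no player is able to predict the old part of
another player. The next lemma provides this. The point is that its first
exponent is very close to~$1$.

\begin{lemma}\label{lem-correlation}
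  Let $\cA$ and $\cB$ be events that are determined by the final views of two
  different players. Then
  \[
    \Pr[\cA\cap\cB]\le\Pr[\cA]^{1-3\gamma}\,\Pr[\cB]^{1/5}.
  \]
\end{lemma}
\begin{proof}
  Let $P$ be the law of the process. We may assume $P(\cA\cap\cB)>0$. Let $Q$
  be $P$ conditioned on $\cA\cap\cB$, and let $I=\ln(1/P(\cA\cap\cB))$. Define
  \[
    x_j=D(X_j\mid\cF_{j-1}),\qquad
    y_j=\begin{cases}
      D(Z_j\mid\cF_{j-1},X_j)&\text{for }j\le0,\\
      D(X'_j,Z_j\mid\cF_{j-1},X_j,M_j)&\text{for }j\ge1.
    \end{cases}
  \]
  By the chain rule, $\sum_j(x_j+y_j)\le I$, and every divergence of the form
  $D(F\mid G)$ is at most~$I$. For $j\le0$ we have $D(\cV_j)\le y_j$. For
  $j\ge1$ we have
  \begin{equation}\label{eq-view}
    D(\cV_j)=D(\cV_{j-r})+D(R_j\mid\cV_{j-r})+D(U_j,Z_j\mid\cV_{j-r},R_j).
  \end{equation}
  We bound the last term of~\eqref{eq-view} once and the middle term in two
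  different ways.

  First, let $G=(\cV_{j-r},R_j)$. Under $P$, the sets
  $(M_j,X'_j\setminus M_j)$ form an $(\eta,1/2)$-pair that is independent
  of~$G$, and $U_j$ is a function of $G$ and $X'_j\setminus M_j$. We
  apply~\eqref{eq-pair-b} with $\eps=\gamma$, and then \eqref{eq-parameters}
  and the conditioning rule. This gives
  \[
    D(U_j\mid G)\le(1+\gamma)\,D(X'_j\mid\cF_{j-1},X_j,M_j)+\gamma I/T .
  \]
  Also $D(Z_j\mid G,U_j)\le D(Z_j\mid\cF_{j-1},X_j,M_j,X'_j)$ by the
  conditioning rule. Hence
  \begin{equation}\label{eq-third}
    D(U_j,Z_j\mid\cV_{j-r},R_j)\le(1+\gamma)\,y_j+\gamma I/T .
  \end{equation}

  Second, under $P$ the sets $(Y_j,R_j)$ form a $(\rho,\delta)$-pair with
  $\rho\le r\delta$ that is independent of~$\cF_{j-r}$. We have
  $D(R_j\mid Y_j,\cF_{j-r})\le x_j$ and
  $D(Y_j\mid\cF_{j-r})\le\sum_{j-r<l<j}x_l$. So \eqref{eq-pair-a}
  and~\eqref{eq-parameters} give
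  \begin{equation}\label{eq-second-b}
    D(R_j\mid\cV_{j-r})\le D(R_j\mid\cF_{j-r})
    \le2x_j+\gamma\sum_{j-r<l<j}x_l .
  \end{equation}

  Third, fix any $k$ with $j-r<k<j$ and let
  $R^*=X_j\setminus(X_k\cup\dots\cup X_{j-1})$. Under $P$, the sets
  $(R^*,X_k)$ form a $(\rho,\sigma)$-pair with $\rho\le\delta$ and
  $\sigma=\delta/(1-\rho)\le2\delta$ that is independent of~$\cF_{k-1}$. By
  \eqref{eq-pair-a} and~\eqref{eq-parameters},
  \[
    x_k\le2D(X_k\mid R^*,\cF_{k-1})+\gamma D(R^*\mid\cF_{k-1}).
  \]
  Adding $(2-\gamma)D(R^*\mid\cF_{k-1})$ to both sides, we obtain
  \[
    x_k+(2-\gamma)D(R^*\mid\cF_{k-1})\le2D(R^*,X_k\mid\cF_{k-1})
    \le2\sum_{k\le l\le j}x_l .
  \]
  Now $R_j$ is a function of $R^*$ and of the $X_l$ with $j-r<l<k$. Therefore
  $D(R_j\mid\cF_{j-r})\le\sum_{j-r<l<k}x_l+D(R^*\mid\cF_{k-1})$, and so
  \begin{equation}\label{eq-second-a}
    (1-\gamma)\,D(R_j\mid\cV_{j-r})\le\sum_{j-r<l\le j}x_l-\frac{x_k}2 .
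  \end{equation}

  Let $\alpha$ and $\beta$ be the sets of steps of the players that determine
  $\cA$ and~$\cB$, and let $\cV^\alpha$ and $\cV^\beta$ be their final views.
  For the steps $j$ of one player, the intervals $(j-r,j]$ are disjoint. For
  $j\in\alpha$ we use \eqref{eq-third} and~\eqref{eq-second-a}, with $k$ the
  step of $\beta$ in this interval. For $j\in\beta$ we use \eqref{eq-third}
  and~\eqref{eq-second-b}. Summing~\eqref{eq-view} gives
  \begin{align*}
    (1-\gamma)\,D(\cV^\alpha)&\le\sum_lx_l-\frac12\sum_{l\in\beta}x_l
                               +\sum_{l\in\alpha}y_l+\gamma I,\\
    D(\cV^\beta)&\le2\sum_{l\in\beta}x_l+2\sum_{l\in\beta}y_l+2\gamma I .
  \end{align*}
  Consequently
  $(1-\gamma)D(\cV^\alpha)+\frac14D(\cV^\beta)\le(1+2\gamma)I$. As $Q$ is
  concentrated on $\cA\cap\cB$, we have $D(\cV^\alpha)\ge\ln(1/P(\cA))$ and
  $D(\cV^\beta)\ge\ln(1/P(\cB))$. The claim follows because
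  $\frac{1-\gamma}{1+2\gamma}\ge1-3\gamma$ and $\frac1{4+8\gamma}\ge\frac15$.
\end{proof}

\begin{lemma}\label{lem-success}
  For every step $j>r$ we have $\Pr[\bar O_j\not\subseteq M_j]\le2/\ell$.
\end{lemma}
\begin{proof}
  Let $G=(\cV_{j-r},R_j)$. Fix $l$ with $j-r<l<j$ and a non-empty set
  $S\subseteq W$. Let $\cB$ be the event $S\subseteq O_l$, and let $\cA$ be
  the event that $\Pr[\cB\mid G]>\mathrm e^{-\tau|S|/320}$. These events are
  determined by the views of different players. By Lemmas~\ref{lem-law}
  and~\ref{lem-correlation},
  \[
    \Pr[\cA]\,\mathrm e^{-\tau|S|/320}\le\Pr[\cA\cap\cB]
    \le\Pr[\cA]^{1-3\gamma}\,\mathrm e^{-\tau|S|/160}.
  \]
  Hence $\Pr[\cA]\le\exp(-\tau|S|/(960\gamma))\le d^{-100|S|}$. Since
  $|W|\le d^{22}$, a union bound shows that, with probability at least
  $1-1/\ell$, none of the events $\cA$ occurs for any $l$ and~$S$.

  Fix such a value of~$G$. If $S\subseteq\bar O_j$, then one of the sets $O_l$
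  contains at least $|S|/r$ vertices of~$S$. There are at most $r\,2^{|S|}$
  choices for $l$ and these vertices. Thus, given~$G$, the set $\bar O_j$ is
  $q$-spread for
  \[
    q=2r\,\mathrm e^{-\tau/(320r)}\le\exp(-\ell^{7/10}),
  \]
  where we used $\tau/r\ge\ell^{11/15}$. As $\eta=\exp(-\ell^{2/3})$,
  Lemma~\ref{lem-mask} applies with $n=d^{22}$ and $\eps=1/\ell$. So the
  optimal coupling fails with probability at most $1/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-matching}]
  Run the process, and let $A_i$ be the hyperedge fixed in the final state of
  player~$i$. We consider three bad events.
  \begin{enumerate}
  \item Some step $j>r$ has $\bar O_j\not\subseteq M_j$. By
    Lemma~\ref{lem-success}, this has probability at most $2rT/\ell=o(1)$.
  \item Some $x\in W$ lies in $O_j$ for all steps $j>r$ of some player. In the
    underlying chain, such a vertex is present during $T-1$ consecutive
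    intervals of length~$\tau$. By Lemma~\ref{lem-law} and mobility, this
    event has probability at most
    $r\,d^{22}\,\mathrm e^{-(T-1)\tau/32}\le r\,d^{-9}=o(1)$.
  \item Some $x\notin W$ lies in $A_i\cap A_{i'}$ for two players $i\ne i'$.
    Let $m=\max\{\mu_i(x),\mu_{i'}(x)\}<d^{-20}$. By Lemmas~\ref{lem-law}
    and~\ref{lem-correlation}, the probability for given $x$, $i$ and $i'$ is
    at most $m^{11/10}\le(\mu_i(x)+\mu_{i'}(x))/d^2$. Summing gives at most
    $r^2/d=o(1)$.
  \end{enumerate}
  For large $d$ there is an outcome in which none of them occurs. We claim
  that $A_1,\dots,A_r$ are pairwise disjoint in this outcome.

  Otherwise, since the third event does not occur, some $x\in W$ lies in the
  final states of two players. We go backwards in time. Suppose that both
  players hold $x$ after a step $j>r$ that belongs to one of them. The current
  state of the other one is $Z_l$ for some $j-r<l<j$. As the first event does
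  not occur,
  \[
    x\in Z_l\cap W\subseteq U_l\cup O_l\subseteq Y_j\cup M_j .
  \]
  The set $U_j$ is disjoint from $Y_j\cup M_j$. So $x\in O_j\subseteq Z_{j-r}$,
  and both players held $x$ before step~$j$ as well. The steps of the remaining
  players change nothing. By induction, $x\in O_j$ for all steps $j>r$ of the
  two players. This is the second bad event, a contradiction.
\end{proof}

It only remains to put the two steps together.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
  The second part follows from Lemma~\ref{lem-lower}, since a rule for $K$ is
  also a rule for every larger value of~$K$.

  For the first part, let $p=10^{-9}\ln\ln d/\ln d$ and $c_1=10^9\mathrm e$,
  so that $K\ge\mathrm e/p$. Let $H$ be $(K,d)$-large. Theorem~\ref{thm-link},
  applied with the uniformity of~$H$, yields a set $C(H)$ such that $H/C(H)$
  is $p$-mobile. This set depends only on $H$ and~$d$. By
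  Theorem~\ref{thm-matching}, any $r$ of these links have a rainbow matching.
\end{proof}

\section{Conclusion}

Sunflower cores can be chosen obliviously exactly when the base is at least
of order $\log d/\log\log d$. This threshold lies strictly between the base
$\log d$ of robust sunflowers and the constant base of the Erd\H os--Rado
conjecture. The whole dependence on $d$ comes from the second step of the
proof. The Mobile Link Theorem needs only a constant base, and together with
Lemma~\ref{lem-lower} it shows that the value of $p$ in the Matching Theorem
is optimal up to a constant factor.

Our proof needs the core to absorb the vertices that cannot be moved, and we
do not know how to do without it. In particular, we leave open whether an
intersecting hypergraph with hyperedges of size $d$ can carry a $q$-spread
distribution with $1/q$ of larger order than $\log d/\log\log d$; the known
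bounds are $\Omega(\log d/\log\log d)$ and $O(\log d)$, see~\cite{ALWZ21}. The
Matching Theorem shows that the links on which we can run a fast chain offer
no such example. We have also not tried to optimize the range of~$r$. It would
be interesting to know whether the threshold is
$\Theta(r+\log d/\log\log d)$ in general.

\end{document}
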